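\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate]{leftmargin=2.5em}
\setlist[itemize]{leftmargin=1.5em}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\tht}{\theta}
\newcommand{\bbR}{\mathbb R}
\newcommand{\ohp}{\overline{\bbR^2_+}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
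\newcommand{\cF}{\mathcal F}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sh}{\mathsf h}
\newcommand{\st}{\mathsf t}
\newcommand{\sy}{\mathsf y}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\slo}{\mathrm{sl}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Finite time blowup at the boundary for inviscid SQG in the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inviscid, unforced SQG equation on the half-plane with Dirichlet boundary condition can blow up in finite time from compactly supported data which are $C^\infty$ up to the boundary. The singularity occurs at exactly one point, and this point lies on the boundary. In particular, the local solutions in $C^{2,\beta}_0$ and $W^{3,p}_0$ constructed by Jeong, Kim and Miura need not be global.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Dirichlet problem for inviscid SQG}

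Write $z=(x,y)$ and $\bbR^2_+=\{y>0\}$. This paper concerns the surface quasi-geostrophic equation
\begin{equation}\label{eq:SQG}\tag{SQG}
\rd_t\tht+u[\tht]\cdot\nb\tht=0,\qquad u[\tht]=(\rd_y\psi,-\rd_x\psi),\qquad \psi=(-\Delta)^{-1/2}\tht,
\end{equation}
in $\bbR^2_+$, with $\tht=0$ on $\{y=0\}$. The operator $(-\Delta)^{-1/2}$ acts on the odd extension of $\tht$.

Constantin and Nguyen \cite{CN} constructed local strong solutions in bounded domains. In the half-plane, Jeong, Kim and Miura \cite{JKM} proved local wellposedness in $C^{2,\beta}_0$ for $0<\beta<1$ and in $W^{3,p}_0$ for $1<p<\infty$. Here the subscript means compact support and zero boundary values. They proposed these classes as a setting in which the boundary might produce a finite time singularity. We show that it does.

\subsection{Main Result}

\begin{maintheorem}\label{thm:main}
There exist $\tht_0\in C_c^\infty(\ohp)$ vanishing to infinite order on $\rd\bbR^2_+$, a time $T_*<\infty$, and a point $z_*\in\rd\bbR^2_+$ such that the solution of \eqref{eq:SQG} with datum $\tht_0$ is smooth on $[0,T_*)\times\ohp$ and has the following properties.
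\begin{enumerate}
\item For every $p\ge0$, $\ \limsup_{t\uparrow T_*}(T_*-t)^p\nrm{\rd_y\tht(t)}_{L^\infty}=\infty$.
\item On each compact subset of $\ohp\setminus\{z_*\}$, every spatial derivative of $\tht$ stays bounded as $t\uparrow T_*$.
\item The velocity is bounded on $[0,T_*)\times\ohp$.
\end{enumerate}
\end{maintheorem}

\begin{remark} We record two consequences and a limitation.
\begin{itemize}
\item By uniqueness, $\tht$ is the solution of \cite{JKM}, so global regularity fails in all of their classes. Since $\delta\tht(\delta t,z)$ is also a solution, the datum can be arbitrarily small in any $C^k$.
\item The odd extension is a solution on $\bbR^2$ with $C_c^\infty$ datum which blows up on its axis of symmetry.
\item The datum changes sign and is specially prepared. We do not claim that the blowup is stable.
\end{itemize}
\end{remark}

\subsection{Discussion on earlier work}

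The singularity problem for SQG goes back to Constantin, Majda and Tabak \cite{CMT}. C\'ordoba \cite{Cor} excluded the simple closing saddle, and He and Kiselev \cite{HK} constructed solutions which either blow up or have unbounded derivatives in infinite time.

Boundary singularities are known for the smoother laws $u=\nb^\perp(-\Delta)^{-1+\alpha/2}\tht$ with $0<\alpha\le1/2$, by the works of Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}, Gancedo and Patel \cite{GP}, and Zlato\v s \cite{Z}. These use data which do not vanish on the boundary. For SQG, where $\alpha=1$, smooth compactly supported data of that kind have no $C^1$ solution at all \cite{JKY}.

Without boundary, Silvestre \cite{Sil} has recently shown that smooth solutions of SQG on $\mathbb T^2$ can blow up. We know that work only through its description in \cite{BXX}, so we do not compare methods, and nothing from it is used here. For generalized SQG see also \cite{CDLM}. Theorem \ref{thm:main} has compactly supported data and places the singularity on a wall. This is a restrictive location: there $\tht$ vanishes and $\nb u$ is diagonal, so neither shear nor rotation is available.

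The general plan, in which each layer prepares a finer and faster one, is the cascade method of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Its unforced versions hide the later layers in the datum as very small seeds. This was done for the Euler equations by OpenAI (see the exposition \cite{ZhE}, and also \cite{ABC}), and for the porous medium equation by Dai \cite{Dai} and Zheng \cite{Zh}. We also borrow four older ideas:
\begin{itemize}
\item approximate solutions of high order as a way to overcome crude growth bounds (Grenier \cite{Gr});
\item the Rayleigh weight in hydrostatic energy estimates (Brenier \cite{Br}, Masmoudi and Wong \cite{MW});
\item instability of SQG shear flows (Friedlander and Shvydkoy \cite{FS});
\item the large response of a nearly critical long wave to slow forcing (Grimshaw and Smyth \cite{GS}).
\end{itemize}
We prove the versions that we need.

\subsection{Ideas and difficulties of the proof}

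The multiplier of SQG is odd, so a short wave is not amplified at leading order. The solution is instead built from nested boundary layers, each of which presses the next one against the wall. Smoothness of the datum forces the next layer to have a very small amplitude. It must therefore be thinned by a very large factor $S'$, while the present layer remains under control.

\medskip\noindent\textbf{The mechanism}. Each layer has two parts. The upper part, the \emph{amplifier}, is a linearly unstable bump. A tiny wave packet grows on it and changes the mean profile. This induces a weak boundary velocity whose shape is the square of the envelope of the packet. The lower part, the \emph{resonator}, consists of four strong monotone fronts at widely separated heights. It is tuned so that both its boundary velocity and one of its long wave speeds almost vanish. It multiplies the weak boundary velocity by a large factor, while its own level curves barely move. The resulting strain thins the next layer by the factor $S'$ before the amplifier leaves the linear regime.

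The envelope rises steeply, has a plateau, and decays slowly. The rise does the thinning. The plateau gives the next wave packet a nearly steady background. The slow decay keeps the next layer from being ejected from the wall.

\medskip\noindent\textbf{Control of the errors}. The Lipschitz norm of the resonator is too large for the usual energy estimate. Each front is monotone, however, and different fronts interact weakly because of the Dirichlet condition. A weighted estimate then loses only a fixed power of $S'$. The seed of the next wave packet is smaller than a much higher power of $1/S'$, so it can be traced back to the initial time.

\subsection{Outline of the paper}

Section \ref{sec:prelim} contains general estimates and the one-dimensional profiles. Section \ref{sec:step} states the inductive step and constructs the approximate solution, and Section \ref{sec:stab} proves its stability. Theorem \ref{thm:main} is proved in Section \ref{sec:end}.

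\subsection{Notation}

Scalars are extended oddly in $y$, and sets are extended by reflection. Put $s=\log y$ and $\Phi[\tht]=\psi/y$. Then
\[
u[\tht]\cdot\nb=\cX_{\Phi[\tht]},\qquad \cX_\Phi:=(\Phi+\Phi_s)\rd_x-\Phi_x\rd_s .
\]
For functions of $y$ alone, $(-\Delta)^{-1/2}$ is
\[
Gg(y)=\frac1\pi\int_0^\infty\log\frac{y+y'}{|y-y'|}\,g(y')\,dy',\qquad (Gg)'(0)=\frac2\pi\int_0^\infty\frac{g(y')}{y'}\,dy'.
\]
On the whole line we put $G_k=(k^2-\rd_y^2)^{-1/2}$, whose kernel is $\pi^{-1}K_0(|ky|)$. A constant $C$ in an exponent is absolute unless it carries a subscript. Multiplicative constants may depend on fixed parameters and on the number of derivatives, but never on the large parameters $Q$ and $S$.

\section{Preliminary Estimates}\label{sec:prelim}

\subsection{Estimates on the velocity}

Let $\cP_r(x)=\frac12r^2(x^2+r^2)^{-3/2}$. This is a probability density with Fourier transform $r|k|K_1(r|k|)$. Writing the difference between the free kernel and its image as an integral gives
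\begin{equation}\label{eq:Phi}
\Phi[\tht](\cdot,y)=\frac1\pi\int_0^\infty\!\!\int_{|1-p|}^{1+p}\cP_{yr}*\tht(\cdot,yp)\,\frac{dr}r\,dp .
\end{equation}

\begin{lemma}\label{lem:vel}
Let $\tht$ be supported in $y_-\le y\le y_+$. Let $\nrm\cdot$ be the supremum in $y$ of the $L^1_x$ or the $L^\infty_x$ norm. Then
\begin{gather*}
\nrm{\Phi}\le C\Big(1+\log\frac{y_+}{y_-}\Big)\nrm\tht,\qquad \nrm{\Phi-y^{-1}G\tht}\le Cy_+\nrm{\tht_x},\\
\nrm{\Phi(\cdot,y)}\le C\Big(\frac{y_+}y\Big)^2\nrm\tht\ \ (y\ge2y_+),\qquad
\nrm{\Phi(\cdot,y)-\Phi(\cdot,0)}\le C\Big(\frac y{y_-}\Big)^2\nrm\tht\ \ (y\le y_-/2).
\end{gather*}
These bounds may be differentiated by $\rd_x$ and $\rd_s$, with derivatives of $\tht$ of the same kind and at most the same order on the right. The first may also be differentiated by $x\rd_x$.
\end{lemma}

\begin{proof}
Use Young's inequality in \eqref{eq:Phi}. The inner measure has mass $\log\frac{1+p}{|1-p|}$, which is locally integrable and is $O(\min(p,1/p))$ away from $p=1$. This gives the first and third bounds. The second follows from $\nrm{\cP_r*g-g}\le Cr\nrm{g_x}$. For the fourth, the inner integral is a symmetric average of $r^{-1}\cP_r$ over $[y'-y,y'+y]$, and we use Taylor's formula. Finally, $\rd_s$ and $x\rd_x$ either fall on $\tht$ or replace $\cP_r$ by $\pm r\rd_r\cP_r$, which has mean zero and the same bounds.
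\end{proof}

\subsection{Polynomial stability}

\begin{definition}\label{def:stable}
Let $\tht$ be a smooth scalar and $u$ a smooth divergence-free field on a time interval $I$. The triple $(\tht,u,\Omega)$ is \emph{$Q$-stable of order $\ell\ge8$} if:
\begin{enumerate}[label=(\roman*)]
\item $|I|\le Q$; the compact sets $\Omega(t)\subset\{|z|\le Q\}$ are transported by $u$; and $\supp\nb_{t,z}\tht\subset\Omega$.
\item $|\rd^\alpha_{t,z}(\tht,u)|\le Q^{1+|\alpha|}$ for $|\alpha|\le\ell$, within distance $1/Q$ of $\Omega$.
\item On $\Omega$, the derivative of the flow of $u$ between any two times is at most $Q$.
\item The propagator of $\rd_t\zeta+u\cdot\nb\zeta+u[\zeta]\cdot\nb\tht=0$ between any two times has norm at most $Q$ on odd $L^2$ functions.
\end{enumerate}
\end{definition}

By (ii), (iii) and Duhamel's formula for trajectories, the bound (iii) persists, with $2Q$, within distance $Q^{-C}$ of $\Omega$. Let $W_1,W_2$ be the push-forwards of $\rd_x,\rd_y$ by the flow, multiplied by a transported cutoff which equals $1$ near $\Omega$. For a given $\omega\in[1,Q]$ let $W_0=\omega^{-1}(\rd_t+u\cdot\nb)$. These three fields commute with $\rd_t+u\cdot\nb$. Differentiating the equation of the flow bounds their derivatives of order $j$ by $C_jQ^{C(j+1)}$. The same holds for the coefficients which express $\nb$ through $W_1,W_2$ near $\Omega$.

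\begin{lemma}\label{lem:stable}
Let $(\tht,u,\Omega)$ be $Q$-stable of order $\ell$, with $Q$ large.
\begin{enumerate}[label=(\alph*)]
\item Let $\delta\le Q^{-C}$. Suppose that $\tilde\tht$ and the divergence-free field $\tilde u$ are $\delta$-close to $\tht,u$ in $C^2$ within $1/(2Q)$ of $\Omega$, and that $\nb_{t,z}\tilde\tht$ is supported within $\delta$ of $\Omega$. Then there are sets $\tilde\Omega$ transported by $\tilde u$, lying between the $\delta$- and the $Q^4\delta$-neighborhoods of $\Omega$, for which (iii) and (iv) hold with $Q^C$.
\item Let $u=u[\tht]$ and $4\le m\le\ell-4$. There is $C_m$ with the following property. Suppose that $R=\rd_t\tht+u\cdot\nb\tht$ and a smooth $\zeta_1$ supported in $\Omega(t_1)$ have $H^m$ norms at most $\delta\le Q^{-2C_m}$. Then the solution of \eqref{eq:SQG} equal to $\tht(t_1)+\zeta_1$ at time $t_1$ exists on $I$. Its difference from $\tht$ has $H^m$ norm at most $Q^{C_m}\delta$, and is supported within $Q^{C_m}\delta$ of $\Omega$.
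\item Suppose that (ii) holds for all $\alpha$, up to constants $C_\alpha$. Let $P\ge Q^C$ and let $w$ be increasing. Suppose that $h$ is supported in $\Omega$, vanishes near the initial time, and satisfies $\nrm{W^\alpha h(t)}_{L^2}\le C_\alpha w(t)P^{|\alpha|}$ for all $\alpha$. Then the solution of the linear equation in (iv), with source $h$ and zero datum, obeys the same bounds with an extra factor $Q^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The claims on trajectories follow from Duhamel's formula as above. For (iv), subtract the purely transported solution to reduce to sources supported in $\tilde\Omega$. In Lagrangian coordinates the equation is a linear ODE in $L^2$. Deform $u$ linearly into $\tilde u$. The derivative of a conjugated Riesz transform along this deformation is conjugate to its commutator with a vector field of Lipschitz norm at most $Q^C\delta$. By Calder\'on's commutator estimate, the coefficient of the ODE changes by at most $Q^C\delta$ in operator norm. Duhamel's formula gives (iv).

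(c) Consider a $j$-fold commutator of the fields $W$ with $\zeta\mapsto u[\zeta]\cdot\nb\tht$. Its kernel is a sum of Calder\'on--Zygmund kernels of degree $-2$ multiplied by smooth functions of $(z,z')$. Freezing these functions on the diagonal leaves a weakly singular kernel. Hence its norm on $L^2$ functions supported near $\Omega$ is at most $C_jQ^{Cj}$. Apply $W^\alpha$ to the equation, use (iv), and induct on $|\alpha|$.

(b) The difference solves $\rd_t\zeta+(u+u[\zeta])\cdot\nb\zeta+u[\zeta]\cdot\nb\tht=-R$. While it is small, its support stays near $\Omega$. By (iv),
\[
\sup_t\nrm\zeta_{L^2}\le Q^C\big(\delta+\sup_t\nrm\zeta_{H^m}^2\big).
\]
Riesz transforms are skew-adjoint, and their commutators with $\nb\tht$ have order $-1$. Thus $|\langle u[g]\cdot\nb\tht,g\rangle|\le Q^C\nrm g_{H^{-1}}\nrm g_{L^2}$. For products of $W_1,W_2$ with $1\le|\alpha|\le m$, this gives
\[
\Big|\frac d{dt}\nrm{W^\alpha\zeta}_{L^2}\Big|\le Q^{C_m}\big(\nrm\zeta_{H^{|\alpha|-1}}+\nrm\zeta^2_{H^m}+\delta\big).
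\]
Induction on $|\alpha|$ and a continuity argument finish the proof, after enlarging $C_m$.
\end{proof}

\subsection{The amplifier}

Fix a nonzero even $f\in C_c^\infty(-1,1)$ which is constant near $0$ and nonincreasing on $(0,1)$. Its velocity on the whole line is $V=-\pi^{-1}\log|\cdot|*f'$. The linearization at wavenumber $k$, and the mean vertical flux of a wave $2\operatorname{Re}(ge^{ikx})$, are
\[
\cB_kg=-ik(Vg-f'G_kg),\qquad \cF_k[g]=2k\operatorname{Im}(\bar g\,G_kg).
\]
Since $G_k$ is self-adjoint, $\int\cF_k[g]\,dy=0$ for every $g$.

\begin{lemma}\label{lem:amp}
There are $k_*,\sigma>0$ and a smooth $g_*$ supported in $\supp f'$ with $\cB_{k_*}g_*=\sigma g_*$ and $\int y\cF_{k_*}[g_*]\,dy>0$. For all integers $j\ne0$ and $p\ge0$, we have $\nrm{e^{\tau\cB_{jk_*}}}\le C_{j,p}e^{\sigma\tau}$ for $\tau\ge0$, on $H^p$ functions supported in $[-2,2]$.
\end{lemma}

\begin{proof}
The function $V$ is odd, and $V=G(f')<0$ on $(0,\infty)$. Let $\mathsf s=-\operatorname{sign}y$. For $g=|f'|v$, the operator $\cB_k$ becomes $-ik\,\mathsf s\cA_k$, where
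\[
\cA_kv=|V|v-G_k(|f'|v)
\]
is self-adjoint on $L^2(|f'|dy)$. The compact operator $|V|^{-1/2}G_k|f'||V|^{-1/2}$ has a positive kernel. Its top eigenvalue is therefore simple, with an even eigenfunction. This eigenvalue decreases strictly and continuously from $\infty$ to $0$ as $k$ increases, so it equals $1$ at one point $k_0$.

Take $k_*$ slightly below $k_0$. For $|j|\ge2$, $\cA_{jk_*}$ is positive definite, so $\mathsf s\cA_{jk_*}$ has real spectrum. The operator $\cA=\cA_{k_*}$ is invertible, is positive on odd functions, and has one negative direction on even functions. On even functions, $(\mathsf s\cA)^2=(\mathsf s\cA\mathsf s)\cA$ has a positive definite first factor. So it is similar to a self-adjoint operator with one simple negative eigenvalue. Since $\mathsf s\cA$ exchanges parity, the spectrum of $-ik_*\mathsf s\cA$ off $i\bbR$ consists of two simple eigenvalues $\pm\sigma$.

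On $H^p$, $\cB_k$ is $-ikV$ plus a compact operator. Its spectrum off $i\bbR$ is discrete. The corresponding generalized eigenfunctions are bounded multiples of $f'$, so they are those found above, which are smooth by the equation. This proves the semigroup bounds. Finally $g_*=ik_*f'G_{k_*}g_*/(\sigma+ik_*V)$, whence
\[
\cF_{k_*}[g_*]=-\frac{2\sigma k_*^2f'|G_{k_*}g_*|^2}{\sigma^2+k_*^2V^2}.
\]
Since $yf'\le0$, its first moment is positive.
\end{proof}

\subsection{The resonator}

Let $\varphi$ be a smooth nondecreasing step from $0$ to $1$, with $\supp\varphi'\subset[1-\delta_0,1+\delta_0]$ and $\int\varphi'\log r\,dr=0$. Put $J=[1-2\delta_0,1+2\delta_0]$ and $\mathcal H=L^2(\varphi'dr)$, and define
\[
V_0(r)=-\frac1\pi\int\log\Big|1-\frac{r^2}{r'^2}\Big|\varphi'(r')\,dr',\qquad \cK\xi=G(\varphi'\xi),\qquad \cL_0=V_0-\cK .
\]
The operator $\cL_0$ is self-adjoint on $\mathcal H$, and
\[
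\pi\cL_0\xi(r)=\int\Big[(\xi(r)-\xi(r'))\log\frac1{|r-r'|}+\xi(r)\log\frac{r'^2}{r+r'}-\xi(r')\log(r+r')\Big]\varphi'(r')\,dr'.
\]
The first term annihilates constants and is at least $\log\frac1{2\delta_0}$ on their orthogonal complement. The other two equal $-(\xi+\langle\xi,1\rangle)\log2$, up to an operator of norm $O(\delta_0)$. We fix $\delta_0$ small. Then $V_0\ge10$ on $J$, and $\cL_0$ has a simple eigenvalue $-\frac2\pi\log2+O(\delta_0)$ with eigenfunction $1+O(\delta_0)$. The rest of its spectrum lies in $[10,\infty)$.

For small $\rho$ put $l=\log(1/\rho)$ and
\[
(\eta_1,\eta_2,\eta_3,\eta_4)=(\rho^{150},\rho^{70},\rho^{30},\rho^{10}),\qquad F(y)=\sum_{i=1}^4c_i\varphi(y/\eta_i),\qquad \sum_i c_i=0.
\]
Write $(GF)'(0)=-u_0$. Since $(GF)'(y)=-\pi^{-1}\int\log|y^2-y'^2|F'(y')\,dy'$, for bounded $c_i$ we have $(GF)'(\eta_ir)=V_i(r)+O(\rho^{40})$ in every $C^p(J)$, where
\[
V_i(r)=-u_0+c_iV_0(r)-\frac2\pi\sum_{j<i}c_j\log\frac{\eta_ir}{\eta_j}.
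\]
Define the long wave operator of the $i$-th front and its transmission factor by
\[
\cL_i=V_i-c_i\cK,\qquad \st_i=1+\tfrac2\pi c_i\langle\cL_i^{-1}r,r^{-1}\rangle_{\mathcal H}.
\]

\begin{lemma}\label{lem:res}
For small $\rho$ and any $u_0\in[0,\rho^4]$, the $c_i$ can be chosen so that the following hold with absolute constants.
\begin{enumerate}
\item $(Cl)^{-1}\le|c_i|\le C$, and $(Cl)^{-1}\le|V_i|\le Cl$ on $J$.
\item $|\st_1|,|\st_3|,|\st_4|\sim1$, $\ \st_2\sim\rho^{-3}$, and $\st_1\st_2\st_3\st_4>0$.
\item $\nrm{\cL_i^{-1}}\le Cl|\st_i|$, $\ \nrm{c_i\cL_i^{-1}r}_{C^p(J)}\le C_p|\st_i|$, and $|V_i'|\le C|c_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $c_2=1$ and $c_1=-p_0/l$ with $p_0\in[0,1]$. The conditions $\sum c_i=0$ and $\frac2\pi\sum c_i\log\eta_i=u_0$ give $c_3=-3+O(1/l)$ and $c_4=2+O(1/l)$. Then
\[
\cL_1=c_1\cL_0-u_0,\quad \cL_2=\cL_0+\tfrac{160}\pi p_0+O(1/l),\quad \cL_3=-\tfrac{80}\pi l+O(1),\quad \cL_4=c_4\big(\cL_0+\tfrac2\pi\log r\big).
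\]
By continuity we can choose $p_0\sim1$ so that the lowest eigenvalue of $\cL_2$ equals $\rho^3$. The rest of its spectrum exceeds $1$, so $\st_2\sim\rho^{-3}$. Moreover $\st_3=1+O(1/l)$, while $\st_1$ and $\st_4$ both equal $1-1/\log2+O(\delta_0)+o(1)<0$. Finally, the identity $\xi=(r+c_i\cK\xi)/V_i$ extends $\xi=\cL_i^{-1}r$ to $J$. It gives the $C^p$ bounds, because $\cK$ gains one Sobolev derivative.
\end{proof}

For functions of $(\tau,X,r)\in\bbR^2\times J$, put $|h|_j=\sup_{\tau,r}e^{-\sigma\tau}\sum_{|\alpha|\le j}\nrm{\rd^\alpha h}_{L^1_X}$.

\begin{lemma}\label{lem:front}
Let $E\ge1$. Let $h$ be smooth and compactly supported in $(\tau,X)$, with time support of length $T$. The solution of $\xi_\tau+E\cL_i\xi_X=h$ which vanishes in the past propagates at speed at most $CEl$, and
\[
|\xi|_j+|E\xi_X|_j\le C_jT\,l^{C(j+1)}|\st_i|\,|h|_{j+C}.
\]
\end{lemma}

\begin{proof}
Finite speed follows from the spectral theorem on $\mathcal H$, and from the scalar transport equation on the rest of $J$. Take the Laplace transform on the line $\operatorname{Re}p=\sigma$. For real $c\ne0$, the inverse of $p+c\,\rd_X$ has a kernel bounded by $|c|^{-1}e^{-\sigma|X/c|}$. The supremum of this bound over $c_-\le|c|\le c_+$ has integral at most $C(1+\log(c_+/c_-))$. The spectral theorem therefore gives $\nrm{\hat\xi}_{L^1_X\mathcal H}\le Cl\nrm{\hat h}_{L^1_X\mathcal H}$. Hence
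\[
\nrm{E\hat\xi_X}_{L^1_X\mathcal H}=\nrm{\cL_i^{-1}(\hat h-p\hat\xi)}_{L^1_X\mathcal H}\le C|p|\,l^2|\st_i|\,\nrm{\hat h}_{L^1_X\mathcal H}.
\]

Now write $(p+EV_i\rd_X)\hat\xi=\hat h+c_i\cK(E\hat\xi_X)$, and differentiate $j$ times in $r$. In $L^1_XL^2(J)$, the right side and the commutator are controlled by $\hat h$ and by fewer than $j$ derivatives of $E\hat\xi_X$; for $j=0$ the last display suffices. The same kernel bound, with $V_i$ in place of $\cL_i$, estimates $\rd_r^j\hat\xi$ and $E\rd_r^j\hat\xi_X$. Each step of this induction loses $|p|\,l^C$ and no further factor $\st_i$. Derivatives in $\tau$ and $X$ commute with the equation. Sobolev embedding in $r$ and inversion of the Laplace transform cost a fixed number of derivatives.
\end{proof}

\subsection{Stretching along the boundary}

We use an envelope $\sh=\sh_1^2$ with $\sh_1\in C_c^\infty(\bbR)$ and $\nrm\sh_{C^2}\le C$. On $(-\infty,3]$ it is fixed once and for all, with
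\[
\sh=0\text{ on }(-\infty,0],\qquad \sh'>0\text{ on }(0,1),\qquad \sh'\ge\sh\text{ on }[0,\tfrac12],\qquad \sh(\tfrac12)=\tfrac12 .
\]
It equals $1$ on a plateau $[1,X_1]$, $X_1\ge3$, and then decreases to $0$ with $\sh'\ge-\vartheta$. The numbers $X_1$ and $\vartheta$ will be chosen later.

\begin{lemma}\label{lem:stretch}
There are absolute constants $\tau_*,C_0,C$ with the following property. Let $\vartheta$ be small and $\lambda\to\infty$. On an interval of length $O(\lambda)$ which contains $[0,\tau_*+1]$, let
\[
U^0(\tau,X)=q(\tau)\sh(X)-\lambda/Z(\tau).
\]
Assume $Z=1+o(1)$ and $0\le q\le2\lambda e^{2\sigma\tau}$, and assume $q=\lambda e^{2\sigma\tau}(1+o(1))$ for $\tau\ge0$. Let $\Gamma^0$ solve $\Gamma^0_\tau+U^0\Gamma^0_X=U^0_X$ with zero datum, and put $\Gamma^*=\max_X\Gamma^0$. Then for some $\tau_1\in[1,\tau_*]$,
\[
\lambda\le\Gamma^*(\tau_1)\le(C_0-2)\lambda,\qquad \Gamma^0(\tau_1,2)\ge\Gamma^*(\tau_1)-C,\qquad \int^{\tau_1}e^{\Gamma^*(\tau)-\Gamma^*(\tau_1)}d\tau\le\frac C\lambda .
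\]
Moreover $\Gamma^*(\tau)\le\Gamma^*(\tau_1)$ for $\tau\le\tau_1$.
\end{lemma}

\begin{proof}
Clearly $\Gamma^*(\tau)\le C\lambda e^{2\sigma\tau}$. Define $\tau_a$ by $e^{2\sigma\tau_a}=4$. For $\tau\ge\tau_a$ let
\[
\mathcal N(\tau)=\{X\in(0,\tfrac12):\tfrac12\le e^{2\sigma\tau}\sh(X)\le\tfrac32\}.
\]
In $\mathcal N$ we have $U^0_X\ge\lambda/3$. In the rest of $[0,2]$ the flow points away from $\mathcal N$ with speed at least $\lambda/3$, whereas the endpoints of $\mathcal N$ move with bounded speed. So a backward trajectory from $X\in[0,2]$ at a time $\tau\in[\tau_a+1,\tau_*]$ enters $\mathcal N$ within time $C/\lambda$. It then stays there until time $\tau_a$. Earlier times contribute at least $-C\vartheta\lambda$ to $\int U^0_X$. Along such a trajectory we obtain
\[
\Gamma^0(\tau,X)\ge\frac\lambda3(\tau-\tau_a)-\lambda,\qquad
|\Gamma^0_X(\tau,X)|\le\int^\tau|U^0_{XX}|\exp\Big(-\int_{\tau'}^\tau U^0_X\Big)d\tau'\le Ce^{2\sigma\tau_*}.
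\]

Let $\tau_1$ maximize $\Gamma^*(\tau)-\lambda\tau/4$ on $[\tau_a+1,\tau_*]$. Then $\Gamma^*(\tau_1)\ge\lambda(\tau_*-\tau_a)/12-\lambda$. Fix $\tau_*$ so large that this exceeds $\lambda+\sup_{\tau\le\tau_a+1}\Gamma^*$. The first, third and last claims follow, and $\tau_1>\tau_a+1$. Along the trajectory through a maximum point of $\Gamma^0(\tau_1,\cdot)$, the derivative of $\Gamma^0$ at $\tau_1$ is at least $\lambda/4$. So $U^0_X>0$ at that point, which must lie in $(0,1)$. The bound on $\Gamma^0_X$ gives the second claim.
\end{proof}

\section{Construction of the next layer}\label{sec:step}

\subsection{The inductive step}

For each integer $m\ge4$ we choose, in this order,
\[
\gamma=\frac1{20m},\qquad \beta=10^{-4}\gamma,\qquad \kappa\ll\frac\beta m,\qquad n\gg C_0m+C_m,\qquad C_*=e^{Cn},\qquad \ell\ge\frac{100n}\kappa .
\]
Here $C_m$ is the constant of Lemma \ref{lem:stable}(b), and $n$ increases with $m$. We then choose $K=K(m)$ large in terms of these parameters for $m$ and for $m+1$. For large $S$ put
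\[
Q=S^\kappa,\qquad \rho=S^{-\beta},\qquad M=\rho^{-6},\qquad E=\rho M,\qquad Y=(\log S)^2,\qquad \lambda=K\log S .
\]
The profile of a layer is
\[
\Pi(b)=f(b-Y)+MF(b),
\]
where $F$ is given by Lemma \ref{lem:res} with $u_0=\lambda/E$. Fix a smooth $\chi\ge0$ which is $0$ below $1/3$ and $1$ above $2/3$.

Given $t_0$ and $\omega$, define the rescaled time $\tau$, the window $I$ and the reduced window $I^-$ by
\[
\tau=\tau_0+\omega(t-t_0),\quad \tau_0=-\frac{2n}\sigma\log S,\qquad I=\{\tau_0-2\le\tau\le\tau_*+3\},\quad I^-=\{\tau_0\le\tau\le\tau_*+1\}.
\]

\begin{definition}
An \emph{$(m,S)$-configuration} consists of numbers $t_0$, $\omega\in[1,Q]$, $D\in[S^{-C_0},S^{-1}]$ and a smooth function
\[
\bar\tht=\Theta+\omega D\,\chi(A)\,\Pi(e^B),\qquad B=s+\Gamma,
\]
on $I$, with velocity $\bar u=u[\bar\tht]$, such that the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item $(\Theta,\bar u,\Omega)$ is $Q$-stable of order $\ell$ for some $\Omega\subset\{|y|\ge2/Q\}$.
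\item The labels $A,B$ are defined on a continuously varying region
\[
\cD(t)=\{x_-(t)\le x\le x_+(t),\ 0<y\le y_+(t,x)\}\subset\{|x|\le Q,\ y\le S^{-\gamma}\}.
\]
We have $A\le1/10$ on its sides and $e^B\ge10Y$ on its top, and the layer is extended by zero. In $\cD$,
\[
|\rd^\alpha_{t,x,s}(A,\Gamma)|\le Q^{1+|\alpha|}\ \ (|\alpha|\le\ell),\qquad |A_s|+|\Gamma_s|\le S^{-2\gamma},\qquad e^\Gamma\le C_*/D .
\]
\item $|(\rd_t+\bar u\cdot\nb)(\Theta,A,B)|\le S^{-8n}$, each on its domain.
\item The boundary velocity $U=\Phi[\Theta]|_{y=0}$ satisfies $|U_x|\le C_*\omega/\log S$. It has a trajectory $x_0(t)$ such that $A\ge9/10$ and $|B|\le(\log S)^{-3/2}$ at the point $(x_0(t),D)\in\cD(t)$.
\end{enumerate}
We let $\cO$ be the closure of the union of $\cD(t_0)$ and the $Q^{-1}$-neighborhood of $\Omega(t_0)$.
\end{definition}

Thus $\Theta$ contains the earlier layers. The current layer has thickness scale $D$ near $x_0$, and time scale $1/\omega$. Primes will denote the objects of the next configuration.

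\begin{proposition}\label{prop:step}
There are an absolute constant $C_2$ and thresholds $S_*(m)$ with the following property. Let $\bar\tht$ be an $(m,S)$-configuration with $S\ge S_*(m)$. Let $m'\in\{m,m+1\}$ and $S'=S^K$. Then there is a smooth $\bar\tht'$ on $I^-$ such that:
\begin{enumerate}
\item $\bar\tht'$ is an $(m',S')$-configuration on a window $I'\subset I^-$, with $\omega'=\lambda^2\omega$ and $t_0'\ge t_0+1/\omega$.
\item On $[t_0,t_0']$, its residual in \eqref{eq:SQG} is at most $(S')^{-n'}$ in $H^{m'}$, and $(\bar\tht',\bar u',\Omega^\sharp)$ is $(S')^{C_2}$-stable of order $\ell'$ for suitable sets $\Omega^\sharp$. Moreover $\cO'\subset\Omega^\sharp(t_0')$, and the $1/S'$-neighborhood of $\Omega^\sharp(t_0)$ lies in $\cO$.
\item $(\bar\tht'-\bar\tht)(t_0)$ is supported in $\cO$, and its $H^m$ norm is at most $S^{-n}$.
\item On $I^-$, $\bar\tht'-\bar\tht$ is at most $S^{-1/2}$ in $C^m$ outside $\cD(t)$, and $|\bar u'-\bar u|+|U'-U|\le S^{-1/2}$. The region $\cD'(t)$ lies within $S^{-1/2}$ of $(x_0(t),0)$.
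\end{enumerate}
\end{proposition}

The proof occupies the rest of this section and the next. We choose an accuracy $N$, large in terms of all the parameters above. We then take $X_1=Cn'$ and $\vartheta$ small in terms of $N$. Finally we take $S$ large.

\subsection{Preliminary reductions}

\noindent\textit{Smoothing.} Mollify $\Theta$ in $(t,x,y)$, and $A,\Gamma$ in $(t,x,s)$, at scale $Q^{-C_1}$. Here $C_1$ is a large absolute constant, and the moments of the kernel of orders $1,\dots,\ell$ vanish. Call the results $\Theta_0,A_0$ and $B_0=s+\Gamma_0$. The change is at most $S^{-10n}$ in $C^{\ell/2}$, and derivatives of every order are now bounded by $C_\alpha Q^{1+C_1|\alpha|}$.

By interpolation, the residuals in (C3) are $O(Q^CS^{-4n})$, and $\rd_sA_0,\rd_s\Gamma_0$ are $O(Q^CS^{-\gamma})$. In these bounds each further derivative costs $Q^C$. The velocity of the layer near $\Omega$ is $O(S^{-1/2})$. So Lemma \ref{lem:stable}(a), with $\delta=Q^{2-C_1}$, gives sets $\Omega_1$ for which $(\Theta_0,u[\Theta_0],\Omega_1)$ is $Q^C$-stable, with derivative bounds of all orders.

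\medskip\noindent\textit{The moving frame.} Let $U_0$ be the boundary velocity of $\Theta_0$. Replace $x_0$ by the trajectory of $U_0$ through $x_0(t_0)$, which moves it by $O(S^{-9n})$. Define $Z$ by $\rd_t\log Z=\rd_xU_0(t,x_0)$ and $\log Z(t_0)=B_0(t_0,x_0,D)$, and set
\[
x=x_0(t)+DZa,\qquad y=Db/Z,\qquad X=\rho a,\qquad L=S^{1/4}.
\]
In these variables, $\omega^{-1}(\rd_t+\cX_\Phi)$ has the same form $\rd_\tau+\cX_{\tilde\Phi}$, with $a,\log b$ in place of $x,s$ and
\[
\tilde\Phi=\frac{\Phi-U_0(t,x_0)-(x-x_0)\rd_xU_0(t,x_0)}{\omega DZ}.
\]
A scalar $\omega Dg$ contributes to $\tilde\Phi$ the quantity $\Psi[g]$, which is $Z^{-1}$ times \eqref{eq:Phi} with kernel $\cP_{br/Z^2}$. We split $\Psi=\Psi^{\rm near}+\Psi^{\rm far}$ by cutting this kernel off smoothly at $|a|\sim L$.

Let $\mathcal U$ be the image of $\{A_0\ge1/7,\ e^{B_0}\le7Y\}$, taken at time $t_0$, under the flow of $\cX_{U_0}$. By Lemma \ref{lem:vel}, the labels change along this flow at a rate $O(Q^C(y^2+DM))$. Hence $\mathcal U$ stays inside $\cD$. The point $(a,b)=(0,1)$ is a trajectory of this flow, so $B_0=O(S^{-\gamma})$ there. Comparing with (C4), we get
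\begin{equation}\label{eq:Z}
|\log Z|\le2(\log S)^{-3/2}.
\end{equation}
The level curves of $B_0$ have slope $O(Q^CS^{-\gamma})$. Therefore
\begin{equation}\label{eq:cone}
y\le DL+|x-x_0|\quad\text{in }\mathcal U.
\end{equation}

\medskip\noindent\textit{Classes of functions.} Let $P=Q^{C_3}$ with $C_3$ a large absolute constant, and let $w=e^{\sigma\tau}$. A function has \emph{size $\delta$} in one of the following classes if its derivatives of every order $j$ are bounded by $C_j\delta P^j$ in the sense indicated.
\begin{itemize}
\item \emph{Outer} functions are supported in $\Omega_1$. The derivatives are $W_0,W_1,W_2$, and the norm is $\sup_\tau w^{-1}\nrm\cdot_{L^2}$.
\item \emph{Slow} functions are defined on $\mathcal U$. The derivatives are $\rd_\tau$, $L\rd_a$, $a\rd_a$, $P^{1/2}\rd_s$, and the norm is $\sup w^{-1}|\cdot|$.
\item \emph{Local} functions are supported in $|a|\le CL$. The derivatives are $\rd_\tau,\rd_X,\rd_s$, and the norm is $\sup_{\tau,b}w^{-1}\nrm\cdot_{L^1_X}$.
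\item \emph{Inner} functions are defined on the region $\mathcal U'$ introduced below. The derivatives are $\rd_\tau,\rd_X,\rd_s$, and the norm is $\sup|\cdot|$.
\end{itemize}
We write $g\lesssim\delta$ if $g$ has size $P^C\delta$. For background coefficients we use the same notation with unweighted supremum norms. Since $\kappa\ll\beta$, each such factor $P^C$ is at most $\rho^{-1/10}$. Note that a local function is bounded pointwise by the $L^1_X$ norm of its $X$-derivative.

In the central box $|a|\le CL$, $b\le4Y$, we have
\begin{equation}\label{eq:box}
\begin{gathered}
\chi(A_0)=1\quad\text{and}\quad B_0-\log b\lesssim S^{-\gamma}\qquad\text{for }b\ge\eta_1/4,\\
\tilde\Phi[\Theta_0]+\Psi[\chi(A_0)\Pi(e^{B_0})]-\frac{G\Pi}{Zb}\lesssim S^{-\gamma/2}.
\end{gathered}
\end{equation}
The first line follows from the values at $(0,1)$ and (C2). For the second, Taylor's formula gives $\tilde\Phi[\Theta_0]\lesssim DL^2$. The second bound of Lemma \ref{lem:vel}, used in the original variables, gives an error $\lesssim MS^{-\gamma}$ for the layer.

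We shall use the following mapping properties.
\begin{itemize}
\item By Lemma \ref{lem:vel}, $\Psi$ preserves slow functions carried by the layer, and $\Psi^{\rm near}$ preserves local functions.
\item The kernel of $\Psi^{\rm far}$ is smooth and $O(b'|a|^{-3})$, where $b'$ is the height of the source. So $\Psi^{\rm far}$ maps a local function of size $\delta$ supported in $b\le4Y$, even when multiplied by $e^{ijk_*a}$, to a slow function $\lesssim\rho^{-1}L^{-3}\delta$.
\item Interactions between $\Omega_1$ and $\mathcal U$ have smooth kernels, whose derivatives cost $Q^C$ each.
\item Let $g$ be local and supported in $|b-Y|\le2$, and let $j\ne0$. On this strip, Taylor expansion of $g$ in $X$ gives
\begin{equation}\label{eq:osc}
b\,\Psi^{\rm near}[ge^{ijk_*a}]=e^{ijk_*a}\big(Z^{-1}G_{jk_*/Z^2}\,g+\text{a term of relative size}\lesssim\rho\big).
\end{equation}
\item For the same $g$ and $b\le1$, the function $\Psi^{\rm near}[ge^{ijk_*a}]$ is smaller than every power of $1/S$, with all derivatives. Indeed, up to such errors, $g$ and the cutoff have $a$-frequencies below $k_*/4$. At the remaining frequencies $\widehat{\cP_r}=O(e^{-cY})$, because $r\ge Y/2$. We discard these terms.
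\end{itemize}

\subsection{The first approximation}

We look for
\begin{gather*}
\bar\tht'=\Theta_0+\zeta+\omega D\big(\chi(A)\Pi(e^B)+g^\loc\big),\\
g^\loc=g+M\sum_ic_i\big(\varphi(r_i)-\varphi(e^B/\eta_i)\big)+\frac{\omega'D'}{\omega D}\chi(A')\Pi'(e^{B'}),\\
g=\sum_jg_je^{ijk_*a},\qquad r_i=e^B/\eta_i-\xi_i .
\end{gather*}
From now on $A,B$ denote unknowns, and $\Pi'$ is the profile for $(m',S')$. The function $\zeta$ is outer, and $A-A_0$, $B-B_0$ are slow. The finitely many $g_j=\overline{g_{-j}}$ are local and supported in $|b-Y|\le2$. The $\xi_i$ are local and defined for $r=b/\eta_i\in J$. Put
\begin{gather*}
\Phi^\slo=\tilde\Phi[\Theta_0+\zeta]+\Psi[\chi(A)\Pi(e^B)]+\Psi^{\rm far}[g^\loc],\qquad \Phi^\loc=\Psi^{\rm near}[g^\loc],\\
\fD^\slo=\rd_\tau+\cX_{\Phi^\slo},\qquad \fD=\fD^\slo+\cX_{\Phi^\loc}.
\end{gather*}
Then $\fD$ is the full transport operator, and \eqref{eq:SQG} follows from the system
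\begin{align}
\fD(\Theta_0+\zeta)&=0,\tag{E0}\\
\fD^\slo A=\fD^\slo B&=0,\tag{E1}\\
\fD g+\cX_{\Phi^\loc}f(e^B-Y)&=0,\tag{E2}\\
\fD\xi_i-\cX_{\Phi^\loc}(e^B/\eta_i)&=0,\tag{E3}\\
\fD A'=\fD B'&=0.\tag{E4}
\end{align}
We work on $[\tau_0-1,\tau_*+2]$, and start with $\zeta=0$, $A=A_0$, $B=B_0$.

\medskip\noindent\textit{The wave.} By \eqref{eq:box} and \eqref{eq:osc}, the principal part of (E2) for $g_j$, $j\neq0$, is $\rd_\tau-\cB_j(\tau)$, where
\[
\cB_j(\tau)v=-ijk_*Z^{-1}\big((Gf(\cdot-Y))'v-f'(\cdot-Y)G_{jk_*/Z^2}\,v\big).
\]
The image of the bump contributes $O(1/Y)$ to its velocity. With \eqref{eq:Z} this gives $\int\nrm{\cB_j(\tau)-\cB_{jk_*}}\,d\tau=o(1)$ on every $H^p$, after translating by $Y$. By Lemma \ref{lem:amp} and Gronwall's inequality, the propagator of $\cB_j(\tau)$ is $O(e^{\sigma(\tau-\tau')})$. Moreover $\rd_\tau v=\cB_1(\tau)v$ has a solution $v=e^{\sigma\tau}(g_*(b-Y)+o(1))$. Set
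\[
g_1=\epsilon\,\sh_1(X)\,v,\qquad g_0=-\epsilon^2\sh(X)\,\rd_b\int_{\tau_0-1}^\tau Z\,\cF_{k_*/Z^2}[v]\,d\tau',\qquad \Upsilon_4=\frac{2\rho}{\pi Z}\int\frac{g_0}b\,db .
\]
The function $g_0$ cancels the mean flux of the wave, and $\Upsilon_4$ is the boundary velocity which it induces in the variable $X$. Integrate by parts and expand $b^{-2}$ at $Y$. The flux has integral zero and positive first moment, so for some $c>0$
\[
\Upsilon_4=c\rho\epsilon^2Y^{-3}\sh(X)\big(e^{2\sigma\tau}-e^{2\sigma(\tau_0-1)}\big)(1+o(1)).
\]

\medskip\noindent\textit{The fronts.} By \eqref{eq:box} and Lemma \ref{lem:vel}, the principal part of (E3) is
\begin{equation}\label{eq:E3}
\rd_\tau\xi_i+Z^{-1}E\cL_i\rd_X\xi_i+r\,\rd_X\Upsilon_i .
\end{equation}
Here $\Upsilon_i$ is the part of $\rho\Phi^\loc|_{b=0}$ generated by $g_0$ and by the fronts above the $i$-th. For $i=4,3,2,1$ we take the static response
\[
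\xi_i=-ZE^{-1}\Upsilon_i\,\cL_i^{-1}r .
\]
It adds $-\frac2\pi Z^{-1}Ec_i\langle\xi_i,r^{-1}\rangle$ to the boundary velocity, so we define $\Upsilon_{i-1}=\st_i\Upsilon_i$. Then $\Upsilon_0=q(\tau)\sh(X)$. Since $\prod\st_i\sim\rho^{-3}$, we can choose $\epsilon\sim\rho(\lambda Y^3)^{1/2}$ so that $q$ satisfies the hypotheses of Lemma \ref{lem:stretch}. The undisturbed resonator contributes $-Eu_0/Z=-\lambda/Z$. Thus the leading boundary velocity is the function $U^0$ of that lemma.

\medskip\noindent\textit{The next layer.} Let $\Gamma^0$ and $\tau_1$ be given by Lemma \ref{lem:stretch}, and let $t_0'$ be the time corresponding to $\tau_1$. Put
\[
b_*=(S')^{-2\gamma'},\qquad \omega'=\lambda^2\omega,\qquad D'=Db_*e^{-\Gamma^0(\tau_1,2)}/Z(\tau_1).
\]
Since $\lambda=\log S'$, we have $D'\in[(S')^{-C_0},(S')^{-1}]$. Let $A^0(\tau,X)$ be transported by $U^0$, starting from a unimodal bump which equals $1$ on $|X|\le(\log S)^3$ and is supported in twice this interval. We take
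\[
A'=A^0,\qquad B'=B^0:=\log(b/b_*)+\Gamma^0\qquad\text{on }\ \mathcal U'=\{A^0\ge1/20,\ e^{B^0}\le20Y'\}.
\]
Both labels are conserved by $\fD^0=\rd_\tau+U^0\rd_X-U^0_X\rd_s$.

Because $U^0_X\ge-\vartheta q$, the backward flow of $U^0$ has Lipschitz constant at most $(S')^{C\vartheta}$, and $\Gamma^0\ge-C\vartheta\lambda$. Hence $A^0,\Gamma^0\lesssim1$ in the inner class, and $b\le b_*(S')^{C\vartheta}\ll\eta_1$ in $\mathcal U'$. The last term of $g^\loc$ has amplitude $O((S')^{-1/2})$, which is far below $S^{-10n}w$.

\subsection{Higher order corrections}

We say that residuals or corrections have \emph{level $\mu$} if they have the following sizes.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{equation}&\text{residual}&\text{unknown}&\text{correction}\\\hline
\text{(E0)}&DS^{-\gamma}\mu&\zeta&DS^{-\gamma}\mu\\
\text{(E1)}&S^{-\gamma}\mu&A,\ B&S^{-\gamma}\mu\\
\text{(E2)},\ j\ne0&\rho\mu&g_j&\rho\mu\\
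\text{(E2)},\ j=0&\rho^2\mu&g_0&\rho^2\mu\\
\text{(E3)},\ i=4,3&\rho^3\mu&\xi_i\text{ and }E\rd_X\xi_i&\rho^3\mu\\
\text{(E3)},\ i=2,1&\rho^3\mu&\xi_i\text{ and }E\rd_X\xi_i&\mu\\
\text{(E4)}&\mu&A',\ B'&\mu
\end{array}
\]
In the last row we also require the $s$-derivatives to be smaller by a factor $(S')^{-3\gamma'}$. The functions $g_j,\xi_i$ of the first approximation have level $\lesssim1$.

\begin{lemma}\label{lem:iter}
The first approximation can be corrected by terms of level $\lesssim\rho$, so that all residuals have level $S^{-N}$ on $I^-$. In the process $P$ is replaced by at most $PQ$.
\end{lemma}

\begin{proof}
Suppose that the residuals have level $\mu\lesssim\rho$, and that the earlier corrections have level $\lesssim\rho$. We go down the table. In each row we solve the principal linear equation with zero datum, using minus the updated residual as the source. The source is cut off near the ends of the time interval, so the interval shrinks slightly. We claim that the corrections have level $\lesssim\mu$ and the new residuals have level $\lesssim\rho\mu$.

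\medskip\noindent\textit{The outer and slow equations.} We solve (E0) by Lemma \ref{lem:stable}(c) at $\Theta_0$. The neglected terms contain $\zeta$ or the velocity of the layer, so they have relative size $\lesssim DM$. The correction changes $\Phi^\slo$ by $\lesssim S^{-\gamma}\mu$.

We solve (E1) along the flow of $\cX_{U_0}$. In the variable $\operatorname{arsinh}(a/L)$, the horizontal part of this flow has a Lipschitz constant independent of $S$, by (C4). Its vertical part is a shift in $s$ whose derivatives cost $Q^C\le P^{1/2}$. So the slow class is preserved. The neglected part of the velocity of $\Theta_0$ is $O(Q^Cy^2)$, and a horizontal derivative of a slow function costs $P/(DL+|x-x_0|)$. By \eqref{eq:cone}, this gives a relative error $\lesssim S^{-\gamma}$. The remaining neglected terms have relative size $\lesssim M/L$.

The correction of $A,B$ affects (E0) by $\lesssim DMS^{-2\gamma}\cdot S^{-\gamma}\mu$, because the layer lies in $y\le S^{-\gamma}$. The outer and slow corrections affect (E2)--(E4) by $\lesssim S^{-\gamma/2}\mu$. Conversely, all later corrections affect (E0) by $\lesssim D^2\mu$. They affect (E1), through $\Psi^{\rm far}$, by $\lesssim\rho^{-7}L^{-3}\mu$. All of these errors have level $\rho\mu$.

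\medskip\noindent\textit{The amplifier.} For $j\neq0$ we invert $\rd_\tau-\cB_j(\tau)$. Its growth matches the weight $w$, so only a factor $\log S$ is lost. By \eqref{eq:box} and \eqref{eq:osc}, the neglected linear terms have relative size $\lesssim\rho$. So do the quadratic terms, since $g\lesssim\rho$. They leave a residual $\lesssim\rho^2\mu$ in every harmonic.

For $j=0$ we then integrate in time. A mean term enters the rest of (E2) only through $\rd_a=\rho\rd_X$, through the errors in \eqref{eq:box}, or multiplied by $g$. It therefore leaves residuals $\lesssim\rho^3\mu$. By Lemma \ref{lem:vel}, the corrections of the fronts affect (E2) by $\lesssim M\eta_4^2\mu=\rho^{14}\mu$.

\medskip\noindent\textit{The resonator.} We invert the first two terms of \eqref{eq:E3} by Lemma \ref{lem:front}, in the time variable $\int Z^{-1}d\tau=\tau+o(1)$. The correction of $g_0$ changes $\rd_X\Upsilon_i$ by $\lesssim\rho^3\mu$. The correction of a front changes $\rd_X\Upsilon$ for the fronts below it by the size of its $E\rd_X\xi_i$. So the updated sources are $\lesssim\rho^3\mu$ for $i=4,3,2$, and $\lesssim\mu$ for $i=1$. Only $\st_2$ is large, and the corrections have the sizes in the table. The terms of (E3) omitted from \eqref{eq:E3} are the following.
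\begin{itemize}
\item Advection by the undisturbed amplifier is $O(\rho\,\rd_X\xi_i)$. It changes by $\lesssim\rho\mu/E$.
\item Replacing $\Psi^{\rm near}$ by $G/(Zb)$ on the front itself gives a relative error $\lesssim E(\rho\eta_i+L^{-2})\lesssim\rho^6$.
\item The lower fronts, the $b$-dependence of the field from above, and the errors in $V_i$ and in \eqref{eq:box} contribute $\lesssim\rho^{20}\mu$, by Lemma \ref{lem:vel}.
\item Every nonlinear term has one of the forms $\Upsilon\,\rd_X\xi$ or $\xi\,\rd_X\Upsilon$, possibly with $s$-derivatives and the operator $\cK$. Here $\Upsilon$ stands for $E\xi_j$ or $\rho g_0$. We have $\sup|\xi_j|\le E^{-1}\nrm{E\rd_X\xi_j}_{L^1_X}$, so these terms change by $\lesssim\mu/E=\rho^5\mu$.
\end{itemize}
Each of them is smaller than the required $\rho^4\mu$.

\medskip\noindent\textit{The next layer.} In $\mathcal U'$, the corrections above change $\rho(\Phi^\slo+\Phi^\loc)$ by $\lesssim\mu$. This quantity differs from $U^0$ by $\lesssim\rho$. So inverting $\fD^0$ gives corrections $\lesssim\mu$ and a residual $\lesssim\rho\mu$.

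By the last bound of Lemma \ref{lem:vel}, an $s$-derivative of the field of the higher layers gains a factor $S^Cb^2\le(S')^{-3\gamma'}$. The field of the new layer itself is smaller still. Since $\fD^0$ commutes with $\rd_s$, the extra bound on $s$-derivatives is preserved. The effect of this correction on the other equations carries a factor $(S')^{-1/2}$. This proves the claim.

\medskip\noindent\textit{Conclusion.} The same list, with $\mu=1$, shows that the first approximation has residuals of level $\lesssim\rho$, once three further terms are checked.
\begin{itemize}
\item The residual of the smoothed configuration is $\lesssim S^{-4n}\ll DS^{-\gamma}\rho w$.
\item The static responses satisfy $\rd_\tau\xi_i\lesssim1/E=\rho^5$.
\item The formula for $\Upsilon_4$ has an error $\lesssim\rho^4$, by Lemma \ref{lem:vel}.
\end{itemize}

Each pass through the table loses an absolute number of derivatives, that is, a factor $P^C$, and gains $\rho$. Hence $O(N/\beta)$ passes suffice. Within a pass, the cost of a derivative grows only through logarithms and through the backward flow of $U^0$. It is thus multiplied by at most $(S')^{C\vartheta}$. We chose $\vartheta$ after $N$, so the total growth is at most $Q$. The time cutoffs can be placed so that $I^-$ survives all the passes.
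\end{proof}

\section{Stability of the layers}\label{sec:stab}

Let $\bar\tht'$ be given by Lemma \ref{lem:iter}. We return to the original variables, and write $u=\bar u'$ and $D_t=\rd_t+u\cdot\nb$. Split
\[
\bar\tht'=\tht^{(0)}+\tht^{(1)}+\tht^{(2)},\qquad \Theta'=\tht^{(0)}+\tht^{(1)},
\]
where $\tht^{(0)}=\Theta_0+\zeta$, $\tht^{(1)}$ is the current layer, and $\tht^{(2)}$ is the next layer. Each derivative of $\Theta'$ or of $A',B'-s$ costs at most $S^C$, where the labels are differentiated in $(t,x,s)$. Each derivative of $\tht^{(2)}$ costs at most $(S')^C$.

We estimate $\tht^{(1)}$ on $I^-$ and $\tht^{(2)}$ on $[t_0,t_0']$. The relevant rates are
\[
\nu_1=C\omega(q+C_*),\qquad \nu_2=\nu_1+C\omega\lambda^2e^{\Gamma^*(\tau)-\Gamma^*(\tau_1)},
\]
with $C$ absolute. The window $I'$ has length $O(n'/\lambda)$ in $\tau$. By Lemma \ref{lem:stretch} and the choice of $K$,
\begin{equation}\label{eq:rates}
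\int_{I^-}\nu_1\,dt+\int_{t_0}^{t_0'}\nu_2\,dt\le C\log S',\qquad \int_{I'}\nu_1\,dt\le Cn',
\end{equation}
again with $C$ absolute. This is what allows $n$ to be chosen before $K$.

\subsection{Estimates of the flow}

Let $r$ be one of the following labels:
\begin{itemize}
\item $r_i$, on the $i$-th front of $\tht^{(1)}$;
\item $e^B$, on the ends $\{1/6\le A\le5/6,\ e^B\ge\eta_1/4\}$, where $\Phi^\loc=0$;
\item $e^{B'}$, on $\mathcal U'$.
\end{itemize}
Then $r_y>0$, and $D_tr$ is at most $S^{-N}(S')^C$ in $C^1$. Put $\varsigma=r_x/r_y$. We claim that
\begin{equation}\label{eq:strain}
|\rd_xu_1|+|\varsigma\,\rd_yu_1|\le\nu_1 .
\end{equation}

In the central box, Lemma \ref{lem:res}(3) shows that the static responses satisfy $E|c_i|\,\nrm{\rd_X\xi_i}_{C^2(J)}\le Cq$, with $C$ absolute. The corrections are smaller by a power of $\rho$. Thus on the $i$-th front
\begin{equation}\label{eq:slope}
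\begin{gathered}
|\rd_xu_1|\le C\omega(q+1),\qquad |\rd_yu_1|\le C\omega M|c_i|/\eta_i,\\
\varsigma=\varsigma^0+\varsigma^1,\qquad |\varsigma^0|\le\frac{Cq\eta_i}{M|c_i|},\qquad |\varsigma^1|\le\frac{\rho^{1/3}\eta_i}M,
\end{gathered}
\end{equation}
where $\varsigma^0$ is supported in $X\in\supp\sh$. This gives \eqref{eq:strain} there. Outside the box, $|\rd_xu_1|\le\omega$ by (C4) and Lemma \ref{lem:vel}. There we also have $|\rd_yu_1|\lesssim\omega\rho^{-156}$, and $|\varsigma|\lesssim S^{-\gamma}$ by \eqref{eq:cone}. In $\mathcal U'$ we have $\rd_xu_1=\omega(U^0_X+O(1))$, and the second term of \eqref{eq:strain} contains the factor $(S')^{-3\gamma'}$. This proves the claim.

Let $(\delta x,\delta y)$ be a vector transported by the flow. The quantity $\delta r=r_x\delta x+r_y\delta y$ is conserved up to a negligible error, and
\[
D_t\,\delta x=(\rd_xu_1-\varsigma\,\rd_yu_1)\,\delta x+r_y^{-1}\rd_yu_1\,\delta r .
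\]
So the derivative of the flow is at most $S^C\exp|\int\nu_1|$ on the fronts and the ends. In $\mathcal U'$ it is at most $(S')^C\exp|\int\nu_1|$.

Next let $y=\sy(x)$ be the curve $e^B=1$, which has small slope. Put $\eta_5=Y$, and let $\Sigma_1,\dots,\Sigma_5$ be the strips occupied by the four fronts and the amplifier. They lie at heights comparable to $\eta_i\sy(x)$. If $z\in\Sigma_j$ and $z'$ lies in or below $\Sigma_i$, with $i<j$, then
\begin{equation}\label{eq:dist}
|z-z'|\ge c\big(|x-x'|+\eta_j\sy(x)+\eta_j\sy(x')\big).
\end{equation}
By cancellation with the image, the velocity kernel at such points is $O(y'|z-z'|^{-3})$, and its gradient is $O(y'|z-z'|^{-4})$. So the resonator contributes $O(C_*\omega M\eta_4^2)$ to $\nb u$ on the strip $|e^B-Y|\le6$. For the amplifier itself we use $\nrm{\nb u[\tht]}_{L^\infty}^2\le C\nrm\tht_{L^\infty}\nrm{\nb^2\tht}_{L^\infty}$. We conclude that $|\nb u|\le\nu_1$ on this strip, so the same bound on the flow holds there. The label $e^B$ changes by $o(1)$ along trajectories in this strip.

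\subsection{The weighted energy estimate}

\begin{lemma}\label{lem:energy}
The $L^2$ propagator of $D_t\zeta+u[\zeta]\cdot\nb\tht^{(1)}=0$ is at most $\rho^{-200}\exp|C\int\nu_1|$. For $\tht^{(2)}$ it is at most $(\rho')^{-200}\exp|C\int\nu_2|$.
\end{lemma}

\begin{proof}
We treat $\tht^{(1)}$ first. Write
\[
\nb\tht^{(1)}=\sum_{i=1}^4d_i\nb r_i+v_5+v_0,\qquad d_i=\omega DMc_i\,\chi(A)\varphi'(r_i).
\]
Here $v_5$ is the gradient of the amplifier, and $v_0$ is the term of the resonator which contains $\nb A$. Then $|v_5|\le CC_*\omega$ and $|v_0|\lesssim\omega\rho^{-156}S^{-\gamma}$. We replace $d_i$ by the exactly transported function with the same value at $t_0$, and put the negligible difference into $v_0$. Each $d_i$ has one sign.

Decompose $\zeta=\zeta_0+\dots+\zeta_5$, with $\zeta_i=d_i\upsilon_i$ for $1\le i\le4$, by solving
\[
D_t\upsilon_i=-u[\zeta]\cdot\nb r_i,\qquad D_t\zeta_5=-u[\zeta]\cdot v_5,\qquad D_t\zeta_0=-u[\zeta]\cdot v_0 .
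\]
The whole initial datum is given to $\zeta_0$. Put $\omega_5=C_*\omega$, $\omega_0=\rho^{200}\omega_5$, and $\omega_i=\omega_5M/\eta_i$ for $1\le i\le4$. Define
\[
\cE=\sum_{i=1}^4\int\frac{|d_i|\,\upsilon_i^2}{\rd_yr_i}+\frac{\nrm{\zeta_5}_{L^2}^2}{\omega_5}+\frac{\nrm{\zeta_0}_{L^2}^2}{\omega_0},\qquad\text{so that}\quad \nrm{\zeta_i}^2_{L^2}\le C\omega_i\cE\quad(0\le i\le5).
\]
Up to a negligible error, $D_t\log\rd_yr_i=\rd_xu_1-\varsigma\,\rd_yu_1$. By \eqref{eq:strain},
\[
\Big|\frac{d\cE}{dt}\Big|\le2\nu_1\cE+2\sum_{i=1}^4\Big|\int\zeta_i\big(u_2[\zeta]+\varsigma u_1[\zeta]\big)\Big|+\frac2{\omega_5}\Big|\int\zeta_5\,v_5\cdot u[\zeta]\Big|+\frac2{\omega_0}\Big|\int\zeta_0\,v_0\cdot u[\zeta]\Big| .
\]
We expand $u[\zeta]=\sum_ju[\zeta_j]$.

\medskip\noindent\textit{Terms containing $\zeta_0$.} By the $L^2$ bound for Riesz transforms, these are at most
\[
C\big(\sqrt{\omega_1\omega_0}+\nrm{v_0}_{L^\infty}\sqrt{\omega_1/\omega_0}\big)\cE\le\rho\,\omega_5\cE .
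\]

\noindent\textit{Diagonal terms.} The amplifier gives $C\nrm{v_5}_{L^\infty}\cE$. For a front, $\int\zeta_iu_2[\zeta_i]=0$ by skew-adjointness. By \eqref{eq:slope}, the term with $\varsigma^1$ is at most $C\rho^{1/3}\omega_5\cE$. For the term with $\varsigma^0$, split $\zeta_i$ at $|a|=L$. The inner part has squared norm at most $C\omega M|c_i|\eta_i^{-1}\cE$, with $C$ absolute, so it contributes $C\omega q\cE$. The velocity of the outer part has $L^2$ norm $O(\rho^{-1}L^{-1})\nrm{\zeta_i}_{L^2}$ on the support of $\varsigma^0$, and its contribution is negligible.

\medskip\noindent\textit{Off-diagonal terms.} Let $1\le i<j\le5$ and $\delta=\eta_i/\eta_j$. By \eqref{eq:dist}, the integral of the velocity kernel over $\Sigma_j$ is $O(\delta)$, and its integral over $\Sigma_i$ is $O(\delta^2\log S)$. By Schur's test, the velocity operator from $L^2(\Sigma_i)$ to $L^2(\Sigma_j)$ has norm $\lesssim\delta^{3/2}$. By skew-adjointness, the same holds for $u_2$ in the opposite direction. The heights were chosen so that
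\[
\sqrt{\omega_i\omega_j}\,\delta^{3/2}\le\omega_5M\eta_i/\eta_j^2\le\rho^4\omega_5\quad(j\le4),\qquad \sqrt{\omega_i\omega_5}\,\delta^{3/2}\le\omega_5M^{1/2}\eta_i\quad(j=5).
\]
The remaining term is $\int\zeta_i\,\varsigma\,u_1[\zeta_j]$. It is $\lesssim\omega_5\sqrt{\omega_j/\omega_i}\,\cE\le\rho^8\omega_5\cE$, by \eqref{eq:slope}.

\medskip
Altogether $|d\cE/dt|\le C\nu_1\cE$. Passing between $\cE$ and the $L^2$ norm costs $C(\omega_1/\omega_0)^{1/2}\le\rho^{-200}$.

For $\tht^{(2)}$ we use the same argument with primed parameters. Now $\xi_i=0$ and $g=0$, so $\varsigma^0=0$. By Lemma \ref{lem:stretch}, $e^{B'-s}\le C/D'$ on $[t_0,t_0']$, and $|v_5|\le C\nu_2$. The small terms are at most $C(\rho')^{1/3}C_*'\omega'\cE\le\omega\cE$.
\end{proof}

We now couple the pieces. Write a solution of the equation linearized at $\Theta'$ as $\zeta^{(0)}+\zeta^{(1)}$, where
\[
D_t\zeta^{(p)}+u[\zeta^{(0)}+\zeta^{(1)}]\cdot\nb\tht^{(p)}=0,\qquad p=0,1,
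\]
and $\zeta^{(0)}$ starts from zero. By Lemma \ref{lem:stable}(a), the propagator for $\tht^{(0)}$ is at most $Q^C$. Let $n_p$ be the supremum of $\exp(-|C\int\nu_1|)\nrm{\zeta^{(p)}}_{L^2}$. The function $\zeta^{(0)}$ is supported in $|y|\ge1/Q$, and $\nrm{(\rd_x,\rd_s)\tht^{(1)}}_{L^2}\le S^{-1/2}$. Duhamel's formula therefore gives
\[
n_0\le Q^Cn_1,\qquad n_1\le\rho^{-200}\big(\nrm{\zeta_{\rm initial}}_{L^2}+Q^CS^{-1/2}n_0\big).
\]
Hence the propagator for $\Theta'$ is at most $S\exp|C\int\nu_1|$.

The function $\Theta'$ is supported in $|y|\ge S^{-C}$, and $\nrm{(\rd_x,\rd_s)\tht^{(2)}}_{L^2}\le(S')^{-1/2}$. The same argument then bounds the propagator for $\bar\tht'$ by $S'\exp|C\int\nu_2|$.

\subsection{Proof of Proposition \ref{prop:step}}

\noindent\textit{The sets.} Let $\Omega'$ be the union of the set given for $(\tht^{(0)},u)$ by Lemma \ref{lem:stable}(a) with $\delta=Q^{7-C_1}$, and the images under the flow of the following sets at time $t_0$:
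\[
\{A\ge\tfrac14,\ |r_i-1|\le\tfrac32\delta_0\},\qquad \{A\ge\tfrac14,\ |e^B-Y|\le4\},\qquad \{\tfrac14\le A\le\tfrac34,\ \tfrac12\eta_1\le e^B\le2Y\}.
\]
The labels are almost conserved on these sets, so $\Omega'$ contains $\supp\nb_{t,z}\Theta'$. Define $\Omega^\sharp$ in the same way, with $\delta=Q^{12-C_1}$ and slightly wider fixed thresholds. Add to it the closure of the image of $\{A^0\ge1/15,\ e^{B^0}\le15Y'\}$. Put $\cD'=\{A^0\ge1/12,\ e^{B^0}\le12Y'\}$.

The margin between $\Omega'$ and the complement of $\Omega^\sharp$ is at least $S^{-C}$. So is the margin between $\Omega^\sharp(t_0)$ and the complement of $\cO$. Since $S^{-C}\gg1/Q'$, both inclusions in (2) hold.

\medskip\noindent\textit{Proof of (2).} Stability follows from the flow and propagator bounds above and the first part of \eqref{eq:rates}. The bound on the residual follows from Lemma \ref{lem:iter} and the choice of $N$.

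\medskip\noindent\textit{Proof of (1).} By the second part of \eqref{eq:rates}, all stability constants of $\Theta'$ on $I'$ are at most $S^C\le Q'$. This is (C1).

Lemma \ref{lem:iter} gives (C3) and the derivative bounds in (C2). On $I'$ the maximum $\Gamma^*$ exceeds $\Gamma^0(\tau_1,2)$ by at most $Cn'$. Hence $e^{\Gamma'}\le C_*'/D'$.

For (C4), we have $|U'_x|\le C\omega\lambda=C\omega'/\log S'$. Let $x_0'$ be the trajectory of $U'$ with $X=2$ at time $\tau_1$. Its speed in $X$ is $U^0+O(\rho^{1/2})=O(\lambda)$. So during $I'$ it stays on the plateau $[1,X_1]$, where $U^0_X=0$. At the point $(x_0',D')$ we therefore have
\[
B'=\log\frac{Z(\tau)}{Z(\tau_1)}+O(\rho^{1/3})=O\big((\log S)^{-2}\big).
\]
This is smaller than $(\log S')^{-3/2}$. Trajectories of $U^0$ move only by $O((\log S)^2)$, so $A'=1+o(1)$ at this point.

\medskip\noindent\textit{Proof of (3).} All changes are supported in $\cO$. The smoothing error is $O(S^{-9n})$. The outer, slow and local terms carry the weight $w(\tau_0)=S^{-2n}$. Taking $m$ derivatives in the original variables costs at most $S^{(C_0+1)m}\le S^{n/2}$.

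It remains to bound the next layer, which has not yet been thinned at time $t_0$. It lies in $y\ge(S')^{-3\gamma'}$, and each derivative costs at most $(S')^{4\gamma'}$. Its amplitude is at most $C\omega'D'M'\le(S')^{-9/10}$. Since $4\gamma'm\le1/5$, its $H^m$ norm is at most $(S')^{-1/2}\ll S^{-n}$.

\medskip\noindent\textit{Proof of (4).} Outside $\cD$ the change is $\Theta_0-\Theta+\zeta$, and $\kappa m\ll1$. The layers have amplitude $O(\omega DM)$, so Lemma \ref{lem:vel} bounds their velocities. Finally, $\cD'$ lies in $|X|\le3(\log S)^3$, $b\le1$. \qed

\section{Finite time blowup}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{The first configuration.} Take $m=4$, $S$ large, and
\[
t_0=0,\qquad \omega=1,\qquad D=1/S,\qquad \Theta=0,\qquad \Omega=\emptyset,\qquad x_0=0 .
\]
On the rectangle $\cD=\{|x|\le1,\ 0<y\le20YD\}$, start from $B=\log(y/D)$ and a fixed bump $A(x)$ with $A(0)=1$ and $A(\pm1)=0$. Apply Picard iteration to $\rd_t(A,B)=-\cX_{\Phi[\bar\tht]}(A,B)$. By Lemma \ref{lem:vel}, each step gains a factor $DM(\log S)^C\le S^{-1/2}$, and each derivative costs a power of $\log S$. Finitely many steps give a $(4,S)$-configuration $\bar\tht_1$.

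\medskip\noindent\textit{Iteration.} Proposition \ref{prop:step} produces $(m_j,S_j)$-configurations $\bar\tht_j$, with $S_{j+1}=S_j^{K(m_j)}$. We take $m_{j+1}=m_j+1$ if $S_{j+1}\ge S_*(m_j+1)$, and $m_{j+1}=m_j$ otherwise. Thus $m_j\to\infty$. Write $t_j$ and $x_j$ for the starting time and the boundary trajectory of $\bar\tht_j$. The windows $I_j$ are nested. Their lengths tend to zero, because $|I_{j+1}|\le Cn_{j+1}/(\omega_j\log S_{j+1})$. So $t_j$ increases to a finite time $T_*$, which lies in every window.

\medskip\noindent\textit{Exact solutions.} Let $\tht^k$ be the solution of \eqref{eq:SQG} with $\tht^k(t_k)=\bar\tht_k(t_k)$. We claim that it exists on $[0,t_k]$, and that for each $j\le k$
\begin{equation}\label{eq:back}
\supp(\tht^k-\bar\tht_j)(t_j)\subset\cO_j,\qquad \nrm{(\tht^k-\bar\tht_j)(t_j)}_{H^{m_j}}\le2S_j^{-n_j}.
\end{equation}
This is trivial for $j=k$. Suppose that it holds for $j+1$. We have $n\gg C_m$, and $C_2$ is absolute. So Proposition \ref{prop:step}(2) and Lemma \ref{lem:stable}(b) continue $\tht^k$ backward to $t_j$, with
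\begin{equation}\label{eq:close}
\sup_{[t_j,t_{j+1}]}\nrm{\tht^k-\bar\tht_{j+1}}_{H^{m_{j+1}}}\le S_{j+1}^{-n_{j+1}/2}\le S_j^{-n_j}.
\end{equation}
At time $t_j$ this difference is supported in $\cO_j$. Adding Proposition \ref{prop:step}(3) gives \eqref{eq:back} for $j$.

Fix $j$. By \eqref{eq:close}, the solutions $\tht^k$ with $k>j$ are bounded in $H^4$ on $[0,t_j]$, and in $H^{m_j}$ at time $t_j$. We have the standard estimate
\[
\Big|\frac d{dt}\nrm\tht_{H^m}\Big|\le C(m)\nrm\tht_{H^3}\nrm\tht_{H^m}.
\]
It bounds them in $H^{m_j}$ on all of $[0,t_j]$. Their supports are also uniformly bounded there. Since $m_j\to\infty$, a subsequence converges in $C^\infty_{\rm loc}([0,T_*)\times\bbR^2)$ to an odd solution $\tht$ with compact support at each time. It satisfies the bounds in \eqref{eq:back} and \eqref{eq:close}. Each $\tht^k$ vanishes near $y=0$, so $\tht_0=\tht(0)$ vanishes to infinite order there.

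\medskip\noindent\textit{The singularity.} At time $t_j$, the function $\bar\tht_j$ changes by $\omega_jD_jM_j$ across its second front, whose width above $x_j$ is less than $D_j$. By \eqref{eq:back},
\[
\nrm{\rd_y\tht(t_j)}_{L^\infty}\ge S_j^{\beta_j},\qquad\text{while}\qquad T_*-t_j\ge\omega_j^{-1}\ge S_j^{-\kappa_j}.
\]
Since $\beta_j/\kappa_j\ge m_j\to\infty$ and $S_j^{\kappa_j}\ge\omega_j\to\infty$, this proves (1).

Summing Proposition \ref{prop:step}(4) shows that $\bar u_j$ and $U_j$ are bounded uniformly in $j$. Together with \eqref{eq:close}, this proves (3).

The same part of the proposition shows that $x_j(T_*)$ converges to some $x_*$. The trajectories $x_j$ have bounded speed, so the regions $\cD_j(t)$, $t\in[t_j,T_*]$, shrink uniformly to $z_*=(x_*,0)$. Take a compact set which avoids $z_*$. For $j$ large, it avoids $\cD_i(t)$ for all $i\ge j$ and $t\in[t_i,T_*]$. On this set, Proposition \ref{prop:step}(4) and \eqref{eq:close} bound $\tht-\bar\tht_j$ in $C^{m_j-2}$, uniformly for $t\in[t_j,T_*)$. The function $\bar\tht_j$ is smooth up to time $T_*$, and $m_j\to\infty$. This proves (2).
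\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BXX} C. Bai, L. Xue and Z. Xue, \emph{Sharp existence threshold and geometry of graph-type Sadovskii patches for the generalized SQG equation}, arXiv:2612.35286.
\bibitem{Br} Y. Brenier, \emph{Remarks on the derivation of the hydrostatic Euler equations}, Bull. Sci. Math. 127 (2003).
\bibitem{CMT} P. Constantin, A. J. Majda and E. Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994).
\bibitem{CN} P. Constantin and H. Q. Nguyen, \emph{Local and global strong solutions for SQG in bounded domains}, Phys. D 376/377 (2018).
\bibitem{Cor} D. C\'ordoba, \emph{Nonexistence of simple hyperbolic blow-up for the quasi-geostrophic equation}, Ann. of Math. 148 (1998).
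\bibitem{CDLM} D. C\'ordoba, \'O. Dom\'inguez, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, \emph{Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime}, preprint, 2026.
\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, preprint, 2024.
\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.
\bibitem{FS} S. Friedlander and R. Shvydkoy, \emph{The unstable spectrum of the surface quasi-geostrophic equation}, J. Math. Fluid Mech. 7 (2005).
\bibitem{GP} F. Gancedo and N. Patel, \emph{On the local existence and blow-up for generalized SQG patches}, Ann. PDE 7 (2021).
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GS} R. H. J. Grimshaw and N. Smyth, \emph{Resonant flow of a stratified fluid over topography}, J. Fluid Mech. 169 (1986).
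\bibitem{HK} S. He and A. Kiselev, \emph{Small scale creation for solutions of the SQG equation}, arXiv:1903.07485.
\bibitem{JKM} I.-J. Jeong, J. Kim and H. Miura, \emph{Wellposedness of inviscid SQG in the half-plane}, arXiv preprint, June 2025.
\bibitem{JKY} I.-J. Jeong, J. Kim and Y. Yao, \emph{On well-posedness of $\alpha$-SQG equations in the half-plane}, arXiv:2305.04300.
\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016).
\bibitem{MW} N. Masmoudi and T. K. Wong, \emph{On the $H^s$ theory of hydrostatic Euler equations}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{Sil} L. Silvestre, work on finite time singularities for SQG on $\mathbb T^2$, cited as reference [76] in \cite{BXX}.
\bibitem{ZhE} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
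\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.
\bibitem{Z} A. Zlato\v s, \emph{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv:2305.02427.
\end{thebibliography}

\end{document}
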